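\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\K}{\mathsf K}
\newcommand{\G}{\mathsf G}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Planar Ising magnetization field with arbitrary boundary conditions.\\ Classification of the critical scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all scaling limits of the critical Ising magnetization field in a smooth simply connected domain, when the boundary condition may vary arbitrarily from edge to edge and with the mesh size. The limits are in bijection with an explicit compact space of pairs, each made of a holomorphic function and a positive harmonic function, and they are conformally covariant. The field converges in law if and only if a single spinor observable converges.
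\end{abstract}

\section{Introduction}

\subsection{Overview}

The critical planar Ising model feels its boundary at macroscopic distances, so its scaling limit depends on the boundary condition. Camia, Garban and Newman \cite{CGN} proved that the magnetization field has a unique, conformally covariant limit when the boundary condition is plus or free. They used the convergence of spin correlations due to Chelkak, Hongler and Izyurov \cite{CHI1}, which grew out of Smirnov's work on fermionic observables \cite{Sm,CS2}.

Furlan and Mourrat \cite{FM} later found the regularity exponent of the field. Chelkak, Hongler and Izyurov \cite{CHI2} extended the convergence of correlations to boundaries made of finitely many plus, minus and free arcs (see also \cite{Iz}). This is the closest earlier result to ours. The recent preprint \cite{OA} treats weak perturbations of the interaction, with plus, minus or free boundary conditions.

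In these convergence theorems the boundary condition is constant on finitely many macroscopic arcs. Yet the Markov property imposes on a subdomain a boundary condition that varies on every scale. It is also known in physics that a boundary magnetic field leads to further limits \cite{CZ,GZ,Ko}. It is thus natural to ask which sequences of boundary conditions have a scaling limit, and what the limits are. We answer both questions.

\subsection{Definitions and main results}

Let $\Omega\ni0$ be a bounded simply connected domain with smooth boundary. Fix a conformal map $\varphi$ onto the unit disc $\D$ with $\varphi(0)=0$. Let $\Omega_a$ be the component of $0$ in $\Omega\cap a\mathbb Z^2$. We merge the outer endpoints of the edges leaving $\Omega_a$ into one \emph{ghost} vertex $\g$, with spin $+1$.

A \emph{boundary condition} is any function $\xi$ from these boundary edges to $[-1,1]$. Put $J_e=\beta_c\xi_e$ on boundary edges and $J_e=\beta_c$ on the others, and write $\sigma_e=\sigma_v\sigma_{v'}$ for $e=vv'$. The Ising measure $\mu^\xi$, with expectation $\E^\xi$, is proportional to $\exp\sum_eJ_e\sigma_e$. The magnetization field is
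\[
\Phi^a=a^{15/8}\sum_{v\in\Omega_a}\sigma_v\delta_v .
\]
The cases treated in \cite{CGN} are $\xi\equiv1$ and $\xi\equiv0$.

\begin{definition}
Let $\M$ be the set of pairs $p=(f,U)$, where $f$ is holomorphic in $\D$, $U$ is positive and harmonic in $\D\setminus\{0\}$, and
\begin{equation}\label{param}
dU=-\re\bigl(f(\zeta)^2\,d\zeta/\zeta\bigr).
\end{equation}
We identify $(f,U)$ with $(tf,t^2U)$ for $t>0$, and write $-p=(-f,U)$. With the normalization $U(1/2)=1$ and locally uniform convergence, $\M$ is compact by Harnack's inequality.
\end{definition}

Plus and free boundary conditions correspond to $(1,-\log|\zeta|)$ and $(0,1)$. A pair that is smooth up to the unit circle, with $U>0$ there, represents a boundary magnetic field $\re f/\sqrt U$ (see Section~\ref{s:dense}). In general the boundary value of $U$ is only a measure.

The lattice counterpart of $p$ is the spinor observable of \cite{CHI1}, which we write in the language of \cite{KC}. A \emph{corner} $c=(v,y)$ is a vertex together with an incident face of the planar graph $\Omega_a\cup\{\g\}$. For a dual path $\gamma$, let $D_\gamma=\exp(-2\sum J_e\sigma_e)$, the sum being over the edges crossed by $\gamma$. Fix a face $o$ at the origin and set
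\[
X_o(v,y)=\E^\xi[\sigma_vD_\gamma],\qquad\gamma\text{ a path from }o\text{ to }y .
\]
We recall in Section~\ref{s:setup} that these numbers are projections of a discrete holomorphic spinor $F_o$. There is also a function $U_a$ with $U_a(\g)=0$ and $U_a(y)-U_a(v)=X_o(v,y)^2$.

From now on, $a$ runs along an arbitrary sequence tending to $0$.

\begin{definition}\label{d:conv}
We write $\xi_a\to(f,U)$ if, for some constants $n_a>0$, locally uniformly in $\Omega\setminus\{0\}$,
\[
n_a^{-2}U_a\to U\circ\varphi,\qquad n_a^{-1}a^{-1/2}F_o\to(f\circ\varphi)\sqrt{\varphi'/\varphi}.
\]
\end{definition}

\begin{theorem}[Scaling limits]\label{main}
There are random distributions $\Phi_{\Omega,p}$, $p\in\M$, with the following properties.
\begin{enumerate}
\item[(i)] For any boundary conditions $\xi_a$, the field $\Phi^a$ converges in law in $\mathcal H^{-3}(\Omega)$ if and only if $\xi_a\to p$ for some $p\in\M$. The limit is then $\Phi_{\Omega,p}$. Every sequence has a subsequence along which this happens.
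\item[(ii)] Every $p\in\M$ is the limit of boundary conditions with values in $\{-1,0,1\}$.
\item[(iii)] The map $p\mapsto\mathrm{Law}(\Phi_{\Omega,p})$ is a homeomorphism from $\M$ onto the set of all scaling limits.
\end{enumerate}
\end{theorem}

\begin{theorem}[Conformal covariance]\label{cov}
If $\xi_a\to p$, then $a^{-k/8}\E^{\xi_a}[\sigma_{z_1}\cdots\sigma_{z_k}]$ converges, locally uniformly over distinct points of $\Omega$. The limits satisfy
\[
\langle\sigma_{z_1}\cdots\sigma_{z_k}\rangle_{\Omega,p}=\prod_i|\varphi'(z_i)|^{1/8}\,\langle\sigma_{\varphi(z_1)}\cdots\sigma_{\varphi(z_k)}\rangle_{\D,p}.
\]
The pushforward of $\Phi_{\Omega,p}$ by $\varphi$ has the law of $|(\varphi^{-1})'|^{15/8}\Phi_{\D,p}$.
\end{theorem}

The parameter in fact governs the whole lattice configuration. Let $\|\cdot\|_K$ be the total variation norm of the marginal on the spins in $K$. We say that $\xi_a$ and $\xi'_a$ \emph{merge} if $\|\mu^{\xi_a}-\mu^{\xi'_a}\|_K\to0$ for every compact $K\subset\Omega$.

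\begin{theorem}\label{tv}
Let $\xi_a\to p$ and $\xi'_a\to p'$. Then $\xi_a$ and $\xi'_a$ merge if and only if $p=p'$.
\end{theorem}

Call a boundary condition \emph{simple} if it discretizes a fixed division of $\partial\Omega$ into finitely many plus, minus and free arcs.

\begin{corollary}\label{list}
Given a compact $K\subset\Omega$ and $\epsilon>0$, there is a finite list of simple boundary conditions with the following property. For small $a$, every $\xi$ satisfies $\|\mu^\xi-\mu^\pi\|_K<\epsilon$ for some $\pi$ in the list.
\end{corollary}

\begin{remark}
The proofs use compactness and give no rates. We do not address the computation of $p$ for particular microscopic patterns.
\end{remark}

\subsection{Brief outline of the proofs}

\subsubsection{The boundary condition in the limit}
A general $\xi$ couples the fermions to an extra amplitude on the boundary, a lattice version of the boundary fermion of \cite{GZ}. This amplitude is positive for $X_o$. Hence, for any observable $X$, it can be cancelled at any chosen boundary point by subtracting a multiple of $X_o$.

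Let $H[X]$ be Smirnov's primitive of the square of $X$. Our main observation is that $\max_tH[X-tX_o]$ behaves as $H[X]$ does under \emph{free} boundary conditions, whatever $\xi$ is. In the limit, this operation is the Moutard transform of generalized analytic functions (see \cite{GN}). We use it in Section~\ref{s:bc} to show that $p$ determines the fermionic two-point function.

\subsubsection{From fermions to spins}
In Section~\ref{s:spins}, a determinant identity handles events that are invariant under the global spin flip. For other events we show that the sign of the ghost can be read from the spins in a small set near the boundary, unless the measure is asymptotically symmetric. This gives Theorem~\ref{tv}.

\subsubsection{Existence and distinctness of the limits}
Section~\ref{s:dense} shows that simple boundary conditions are dense in $\M$. Convergence and covariance are then inherited from \cite{CHI2} (Section~\ref{s:field}). Section~\ref{s:inj} recovers $p$ from the law of the field. Technical estimates are collected in the Appendix.

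\section{Setup for the proof of convergence}\label{s:setup}

Constants $c,C$ may depend on the domain and on the compact sets involved, but never on $a$ or $\xi$. We often drop the index $a$.

\subsection{Solutions and their primitives}

Let $e=vv'$ separate the faces $y,y'$, and put $c_e=\cosh2J_e$, $s_e=\sinh2J_e$. Prolonging $\gamma$ across $e$ multiplies $D_\gamma$ by $c_e-s_e\sigma_e$. Hence $X=X_o$ satisfies
\begin{equation}\label{prop}
X(v,y')=c_eX(v,y)-s_eX(v',y),\qquad X(v',y')=c_eX(v',y)-s_eX(v,y).
\end{equation}
(The sign of $s_e$ is reversed if $e$ has already been crossed.) Moving the end of $\gamma$ once around $v\in\Omega_a$ changes the sign of $X(v,\cdot)$, as one sees by flipping $\sigma_v$.

We call a multivalued function with these two properties a \emph{solution}. In a simply connected region, solutions form a real vector space. The \emph{ghost amplitudes} of a solution are the values $\alpha_y=X(\g,y)$, continued along the boundary by \eqref{prop}. For $X_o$ they equal $\E^\xi[D_\gamma]>0$.

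For a corner $c_0=(v_0,y_0)$, the fermionic two-point function is
\[
G^\xi((v,y),c_0)=\E^\xi[\sigma_v\sigma_{v_0}D_\gamma],\qquad\gamma\text{ a path from }y_0\text{ to }y .
\]
It is a solution away from $c_0$. Its ghost amplitude changes sign after one turn along the boundary, as one sees by flipping all spins of $\Omega_a$. Thus $G^\xi(\cdot,c_0)-tX_o$ is a solution on the double cover of an annular neighbourhood of $\partial\Omega$.

By \eqref{prop}, $X(v,y)^2-X(v',y)^2$ does not change when $y$ is replaced by $y'$. So we can define $H=H[X]$ by
\[
H(v)-H(y)=X(v,y)^2,\qquad H(\g)=0 .
\]
We write $H[X,X']$ for the associated bilinear form. In particular $U_a=-H[X_o]$. Set
\[
\kappa_e=(\sqrt2-1)(1+c_e)\in[4/5,1],\qquad\Delta H(v)=\sum_{e=vv'}\kappa_e\,(H(v')-H(v)).
\]
On interior edges $\kappa_e=1$. The next lemma extends the subharmonicity of \cite{Sm,CS2} to all boundary conditions.

\begin{lemma}\label{sub}
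Let $X$ be a solution around $v\in\Omega_a$.
\begin{enumerate}
\item[(a)] $\Delta H(v)\ge0$.
\item[(b)] $X(v,y)^2\le C\max_{v'\sim v}(H(v')-H(v))$ for each face $y$ at $v$.
\item[(c)] If $v\g$ is a boundary edge between $y$ and $y'$, and $\alpha_y\alpha_{y'}\le0$, then $H(v)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_3,X_4=-X_0$ be the successive values around $v$. Put $\delta_j=X_j^2+X_{j+1}^2-2\sqrt2X_jX_{j+1}$. For the $j$th edge $e=vv'$, \eqref{prop} gives
\begin{equation}\label{inc}
s_e^2\,(H(v')-H(v))=X_j^2+X_{j+1}^2-2c_eX_jX_{j+1}.
\end{equation}
If $s_e\ne0$, then $1<c_e\le\sqrt2$, and so
\[
\kappa_e(H(v')-H(v))-\delta_j=\tfrac12\Bigl(\frac{\kappa_e}{c_e-1}-1-\sqrt2\Bigr)(X_j-X_{j+1})^2\ge0 .
\]
If $s_e=0$, the left side is $\kappa_e\alpha_y^2\ge0$.

For antiperiodic sequences of length four, $\sum X_jX_{j+1}\le\cos(\pi/4)\sum X_j^2$. So $\sum\delta_j\ge0$, which proves (a).

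Some product $X_jX_{j+1}$ is nonpositive. If all $\delta_i\le0$, this forces $X_j=X_{j+1}=0$, and then $X=0$. By homogeneity and compactness, $\max\delta_i\ge c\sum X_i^2$. This proves (b).

Part (c) is \eqref{inc} with the roles of $v$ and $\g$ exchanged. When $s_e=0$ we have $\alpha_y=\alpha_{y'}=0$, and $H(v)=X(v,y)^2$.
\end{proof}

The random walk associated with $\Delta$ is killed with probability at least $1/5$ at each visit to a neighbour of $\g$. It therefore obeys the weak Beurling estimate. As in \cite{CS1}, its Green function and the harmonic measures of arcs converge to the continuous ones.

\subsection{Known results}

We use the following facts.

\begin{enumerate}
\item[(F1)] \cite{Sm,CS2} On interior edges, \eqref{prop} is s-holomorphicity. The four values around $e$ are $\re(\bar\eta_cF(e))$ for a complex number $F(e)$, where $\eta_c$ depends, up to sign, only on the orientation of $c$. With this choice of signs, $X$ is discrete harmonic on the corners of each orientation. On interior faces $H$ is superharmonic, with equality only if $F$ is constant around the face.

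We normalize $\eta_c$ so that if $a^{-1/2}F_a\to F$ locally uniformly, then the increments of $H$ converge to those of $\re\int F^2dz$. The limit $F$ is holomorphic, and we write $X_a\to F$.

\item[(F2)] \cite{CCK,CHI2} With these signs $G^\xi$ is antisymmetric. There is a full-plane kernel $G_\infty$ such that $G^\xi-G_\infty$ is a solution in each variable at all interior points. It satisfies $|G_\infty(c,c_0)|\le Ca/|c-c_0|$ and $a^{-1/2}G_\infty(\cdot,c_0)\to\tau/(z-z_0)$. The residues $\tau$ for the four orientations of $c_0$ span $\mathbb C$ over $\mathbb R$.

\item[(F3)] \cite[Theorems 1.1, 1.2 and Section 3]{CCK} The partition function is a multiple of the Pfaffian of an antisymmetric matrix $\K^\xi$. In the interior, this matrix has bounded entries and bounded range, and does not depend on $\xi$.

Call $O$ \emph{Gaussian} if it is a product of factors $\lambda_e+\lambda'_e\sigma_e$ over interior edges. Inserting $O$ changes the weights of these edges, so
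\[
\E^\xi[O]=c_O\operatorname{Pf}(\K^\xi+V_O)/\operatorname{Pf}\K^\xi .
\]
Here $c_O$ and $V_O$ do not depend on $\xi$, and $V_O$ is supported at these edges. Let $G_O$ be defined like $G$ with the extra factor $O$. Away from the support of $O$, the entries of $(\K^\xi+V_O)^{-1}$ and the values of $G_O/\E^\xi[O]$ are fixed local affine functions of each other. Fermions obey Wick's rule, also in the presence of a spin insertion.

\item[(F4)] \cite{CHI1} For plus boundary conditions, $\E^+[\sigma_z]\asymp a^{1/8}$. Moreover Definition~\ref{d:conv} holds with limit $(1,-\log|\zeta|)$ and $n_a\asymp a^{1/8}$. This fixes our sign convention.

\item[(F5)] \cite{CHI2} For simple boundary conditions, the rescaled spin correlations converge locally uniformly to continuous functions, covariant as in Theorem~\ref{cov}. For plus boundary conditions, rescaled mixed correlations of spins, fermions and energies $\varepsilon_e=\sqrt2\sigma_e-1$ converge. The limits obey the fusion rule $\sigma_z\sigma_w=r^{-1/4}(1+\frac r2\varepsilon_z+o(r))$ as $r=|z-w|\to0$, up to the normalization of the fields.
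\end{enumerate}

\begin{lemma}\label{reg}
Let $X$ be a solution in a connected open set $V\subset\Omega$, and let $K\subset V$ be compact. Suppose that $H\le M$ on the vertices in $V$, and $H\ge-M$ at some vertex in $K$. Then $|H|\le CM$ and $X^2\le CMa$ on $K$.
\end{lemma}

\begin{proof}
This is the regularity theory of \cite{CS2}. The function $M-H$ is nonnegative and superharmonic, and is at most $2M$ at one point. By the Riesz decomposition and the usual Green function bounds, its increments have average size at most $CMa$ near $K$. By Lemma~\ref{sub}(b), so does $X^2$. Harmonicity of $X$ turns this into a uniform bound, and the bound on $H$ follows.
\end{proof}

The next two estimates are proved in the Appendix. The first holds in any smooth simply connected domain, and the second in any such domain containing $0$.

\begin{lemma}\label{apriori}
On compact subsets of $\Omega\times\Omega$, $|G^\xi-G_\infty|\le Ca$. Also, $H[a^{-1/2}G^\xi(\cdot,c_0)]$ is bounded on compact sets away from $c_0$.
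\end{lemma}

\begin{lemma}\label{norm}
On compact subsets of $\Omega\setminus\{0\}$, $ca^{1/4}\le U_a\le Ca^{1/4}$ and $|X_o|\le Ca^{5/8}$.
\end{lemma}

\section{The boundary condition in the scaling limit}\label{s:bc}

\subsection{Compactness}

\begin{proposition}\label{compact}
Every sequence $\xi_a$ has a subsequence converging to some $p\in\M$.
\end{proposition}

\begin{proof}
By Lemma~\ref{sub}(a), $U_a$ is superharmonic on $\Omega_a$, and it vanishes at $\g$. If it vanished on $\Omega_a$, Lemma~\ref{sub}(b) would give $X_o=0$ at all corners of vertices of $\Omega_a$. Then $U_a(v)=\alpha_y^2>0$ next to $\g$, which is absurd. So $U_a>0$.

Let $n_a^2$ be the value of $U_a$ near $\varphi^{-1}(1/2)$. Lemma~\ref{reg} gives subsequential limits $f,U$ in the punctured disc satisfying \eqref{param}. The function $f$ is single-valued because $F_o$ branches around $o$. Since $U>0$, it has at most a logarithmic singularity at $0$. Hence $f$ is holomorphic at $0$.
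\end{proof}

For $\xi\equiv0$, the spinor $X_o$ vanishes in the interior by symmetry, so the limit is $(0,1)$.

\subsection{Functions of free type}

We use the coordinate $\zeta=re^{i\theta}=\varphi(z)$, and write $\mathbf n=-e^{i\theta}$. A function $S$ defined near the boundary is \emph{of free type} if there is a nonnegative $g\in L^1(d\theta)$ such that
\begin{equation}\label{free}
\lim_{\delta\to0}\frac1\delta\int_{1-2\delta}^{1-\delta}\int_0^{2\pi}|\nabla S-g(\theta)\mathbf n|\,d\theta\,dr=0 .
\end{equation}

\begin{lemma}\label{freetype}
Let $S_a$ be subharmonic outside a compact set $B\subset\Omega$, with $S_a(\g)=0$ and $S_a\ge0$ at all neighbours of $\g$. Suppose that, locally uniformly in $\Omega\setminus B$, $S_a\to S$ and the increments of $S_a$ are $O(a)$. Then $S$ is of free type.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ near $B$ and to $1$ near $\partial\Omega$. Regard $\varrho_a=\Delta(\chi S_a)$ as a measure. Its negative part has bounded mass and lives on a fixed compact set. For a boundary arc $I$ with harmonic measure $\omega_a(\cdot,I)$, Green's formula gives
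\begin{equation}\label{flux}
-\sum_v\omega_a(v,I)\varrho_a(v)=\sum_{e=v\g\in I}\kappa_eS_a(v)\ge0 .
\end{equation}
Taking $I=\partial\Omega$ shows that $\varrho_a$ has bounded total variation.

Let $\varrho$ be the restriction to $\Omega$ of a weak limit of $\varrho_a$, transported to $\D$. Since the Green function $\mathcal G$ vanishes on the boundary,
\[
\chi S=-\int\mathcal G(\cdot,w)\,d\varrho(w).
\]
The mass lost to the boundary is nonnegative, so \eqref{flux} yields $-\int\omega(w,I)\,d\varrho(w)\ge0$ for all $I$. In other words, $g=-\int P(w,\cdot)\,d\varrho(w)$ is nonnegative, where $P$ is the Poisson kernel.

For each $w$, \eqref{free} holds for the pair $\mathcal G(\cdot,w)$, $P(w,\cdot)$. The averages in \eqref{free} for these pairs are bounded uniformly in $w$ and $\delta$, because
\[
|\nabla\mathcal G(\zeta,w)|=\frac{1-|w|^2}{2\pi|\zeta-w|\,|1-\bar w\zeta|}.
\]
Dominated convergence with respect to $|\varrho|$ completes the proof.
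\end{proof}

\subsection{The parameter determines the fermions}

\begin{proposition}\label{ferm}
If $\xi_a\to p$ and $\xi'_a\to p$, then $G^{\xi}-G^{\xi'}=o(a)$ locally uniformly.
\end{proposition}

\begin{proof}
Divide $X_o$ by $n_a$. Write $F_0$ and $U$ for the limits of $X_o$ and $U_a$, as functions on $\Omega$. Let $X=a^{-1/2}G^\xi(\cdot,c_1)$, with $c_1\to z_1\in\Omega$. By Lemma~\ref{apriori}, along a subsequence $X\to F$ and $H[X]\to h$.

The function $H[X,X_o]$ lives on the double cover of an annulus along $\partial\Omega$, and it changes sign between the sheets. Its increments converge, so it converges to the unique such function $M$ with $dM=\re(FF_0\,dz)$. Define
\[
S_a=\max_{t\in\mathbb R}H[X-tX_o]=H[X]+H[X,X_o]^2/U_a .
\]
As a maximum of subharmonic functions, $S_a$ is subharmonic near the boundary, and we set $S_a(\g)=0$. Let $v\g$ be a boundary edge with adjacent face $y$. Since $\alpha_y(X_o)>0$, we can choose $t$ with $\alpha_y(X-tX_o)=0$. Lemma~\ref{sub}(c) then gives $S_a(v)\ge0$. By Lemma~\ref{freetype},
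\begin{equation}\label{bc}
S=h+M^2/U\quad\text{is of free type.}
\end{equation}

The rest of the proof uses only \eqref{bc}. Put $R=F+(M/U)F_0$. Since $dU=-\re(F_0^2dz)$, we have $dS=\re(R^2dz)$. Write $R\sqrt{dz}=\rho\sqrt{d\zeta/\zeta}$. Then
\[
|\rho|^2=r|\nabla S|,\qquad2(\re\rho)^2=r(|\nabla S|+\partial_rS).
\]
On the annuli in \eqref{free}, the averages of $|\rho|^2$ are thus bounded, and those of $(\re\rho)^2$ tend to $0$.

Define $F',M',R',\rho'$ in the same way from $G^{\xi'}(\cdot,c_2)$, where $c_2\to z_2\ne z_1$. Then
\[
\re(RR'dz)=\re(FF'dz)+d(MM'/U),
\]
and $MM'$ is single-valued. So, for all $r$ close to $1$,
\[
\re\oint_{|\varphi|=r}FF'dz=-\int_0^{2\pi}\im(\rho\rho')\,d\theta .
\]
The left side does not depend on $r$. The average of the right side over $r\in[1-2\delta,1-\delta]$ tends to $0$ by Cauchy--Schwarz. Hence the left side vanishes.

The same holds with $F'$ replaced by the limit $F''$ of $a^{-1/2}G^\xi(\cdot,c_2)$. The difference $F'-F''$ is holomorphic in $\Omega$, so the residue theorem gives $\im(\tau(F'-F'')(z_1))=0$. Varying the orientation of $c_1$, we get $F'=F''$ by (F2). The sources and subsequences were arbitrary, so the claim follows.
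\end{proof}

\section{From fermions to spins}\label{s:spins}

In this section $\mu=\mu^\xi$ and $\mu'=\mu^{\xi'}$. A bar denotes the image under the global spin flip, so $\bar\mu=\mu^{-\xi}$.

\begin{proposition}\label{pm}
Suppose that $G^\xi-G^{\xi'}=o(a)$ locally uniformly. Then, along a subsequence, $\xi'_a$ merges with $\xi_a$ or with $-\xi_a$.
\end{proposition}

\subsection{Even events}

Let $B\Subset B'\Subset\Omega$ be smooth closed topological discs, and let $O$ be Gaussian and supported in $B$. Put
\[
\G=(\K^\xi)^{-1},\qquad\G'=(\K^{\xi'})^{-1},\qquad\G'_O=(\K^{\xi'}+V_O)^{-1}.
\]
Let $\mathsf D$ be the restriction of $\G-\G'$ to $B'\times B'$, extended by zero, and let $\mathsf E=\K^{\xi'}\mathsf D\,\K^{\xi'}$.

The matrices $\K^\xi$ and $\K^{\xi'}$ agree in the interior. So $\mathsf E$ is supported on $\Gamma\times\Gamma$, where $\Gamma$ consists of $O(1/a)$ indices next to $\partial B'$. In the Hilbert--Schmidt norm,
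\[
\|\mathsf E\|_{\rm HS}\le Ca^{-1}\max|\mathsf D| .
\]
With $\mathsf T=(I+V_O\G')^{-1}V_O$, we have $\G'\mathsf T\G'=\G'-\G'_O$. Since $\mathsf D=\G'\mathsf E\G'$, (F3) gives
\begin{equation}\label{det}
\Bigl(\frac{\E^\xi[O]}{\E^{\xi'}[O]}\Bigr)^2=\frac{\det(I+V_O\G)}{\det(I+V_O\G')}=\det(I+\mathsf T\mathsf D)=\det\bigl(I+\mathsf E(\G'-\G'_O)\bigr).
\end{equation}

Take for $O$ the indicator that $\sigma_B=\pm\eta$, which is $\prod_{e\subset B}(1+\eta_e\sigma_e)/2$. There are finitely many simply connected subdomains of $\Omega\setminus B$ such that any two points of $\Gamma$ lie well inside one of them. Condition on the spins outside this subdomain, and apply Lemma~\ref{apriori} in it. This shows that $\G'-\G'_O=O(a)$ on $\Gamma\times\Gamma$, uniformly in $\eta$. So this block has bounded Hilbert--Schmidt norm.

Under the hypothesis of Proposition~\ref{pm}, $\|\mathsf E\|_{\rm HS}\to0$, and the determinant tends to $1$. Therefore
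\begin{equation}\label{even}
(\mu+\bar\mu)(\sigma_B=\eta)=(1+o(1))\,(\mu'+\bar\mu')(\sigma_B=\eta),\quad\text{uniformly in }\eta .
\end{equation}

\subsection{Odd events}

Let $A\subset\Omega$ range over finite unions of closed rational squares. After passing to a subsequence, we may assume that all the limits
\[
\Lambda(A)=\lim_{a\to0}\max_\eta\Bigl|\log\frac{\mu(\sigma_A=\eta)}{\bar\mu(\sigma_A=\eta)}\Bigr|
\]
exist, and likewise for $\mu'$. They increase with $A$. By the mixing estimate of Lemma~\ref{mix}(a), they are bounded as long as $A$ stays away from $\partial\Omega$.

\begin{lemma}\label{pin}
Suppose that $\sup\{\Lambda(A):\operatorname{diam}A\le\epsilon\}<\infty$ for some $\epsilon>0$. Then $\xi_a$ and $-\xi_a$ merge.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pm}]
Put $\nu=\mu-\bar\mu$ and $\nu'=\mu'-\bar\mu'$. If both tend to $0$ on every compact set, \eqref{even} concludes. Otherwise, by symmetry and along a subsequence, $\|\nu\|_{K_0}\ge c$ for some compact $K_0$. Fix a compact $K\supset K_0$.

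By Lemma~\ref{pin}, for each $\epsilon$ there is $A$ with $\operatorname{diam}A\le\epsilon$ and $\Lambda(A)>1/\epsilon$. For small $\epsilon$, this set is near $\partial\Omega$, hence far from $K$. For small $a$, we can choose $\eta$ so that
\[
w=\frac{\nu(\sigma_A=\eta)}{(\mu+\bar\mu)(\sigma_A=\eta)}\ge1-C\epsilon .
\]
Define $w'\in[-1,1]$ similarly from $\mu'$, with the same $\eta$.

By Lemma~\ref{mix}(b), conditioning on $\sigma_A=\eta$ changes each of $\mu,\bar\mu,\mu',\bar\mu'$ by $O(\epsilon^\lambda)$ on $K$. So $\mu+\bar\mu$, conditioned on $\sigma_A=\eta$, equals $\frac12(\mu+\bar\mu+w\nu)+O(\epsilon^\lambda)$ on $K$. The same holds with primes. Applying \eqref{even} with $B\supset K\cup A$, we obtain
\[
\|w\nu-w'\nu'\|_K\le C\epsilon^\lambda+o(1).
\]
Along a subsequence, therefore, $\|\nu-\vartheta\nu'\|_K\to0$ for some $\vartheta\in[-1,1]$.

It follows that $\|\nu'\|_{K_0}$ is also bounded below. Exchanging the roles of $\nu$ and $\nu'$ shows that $|\vartheta|=1$. The sign is determined on $K_0$, so it does not depend on $K$. Together with \eqref{even}, this proves the proposition.
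\end{proof}

\begin{proof}[Proof of Lemma~\ref{pin}]
Let $B_\delta$ be the set of vertices at distance at least $\delta$ from $\partial\Omega$, and let $\Gamma$ be its inner vertex boundary. On $B_\delta$ we have $\mu=e^L\bar\mu$. Here $L$ is a function of $\sigma_\Gamma$, namely the logarithm of the ratio of the partition functions outside $B_\delta$ for $\xi$ and $-\xi$. In particular $L(-\eta)=-L(\eta)$.

We first bound $L$. Let $\eta,\eta'$ differ on a set of diameter at most $\epsilon/4$. Let $A$ be the part of $\Gamma$ within distance $\epsilon/4$ of that set. By Lemma~\ref{mix}(a), the conditional laws of $\sigma_{\Gamma\setminus A}$ given $\eta_A$ and given $\eta'_A$ are comparable, under both $\mu$ and $\bar\mu$. The hypothesis then gives $|L(\eta)-L(\eta')|\le C$. One can go from $\eta$ to $-\eta$ in $O(1/\epsilon)$ such steps. So $|L|\le C$ for small $a$, with $C$ independent of $\delta$.

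Now cut $\Gamma$ into $N$ consecutive pieces of diameter of order $1/N$, where $3$ divides $N$. A path outside $B_\delta$ that joins one piece to a nonadjacent piece must go through one of two bottlenecks of size $O(\delta)$. So, by Lemma~\ref{mix}(b), the effect on $L$ of modifying one piece depends only on that piece and its two neighbours, up to an error $O((N\delta)^\lambda)$.

Changing the pieces one at a time from $+$ to $\eta$, we get
\[
L=L(+)+\sum_{i=1}^NL_i+O(N(N\delta)^\lambda).
\]
Each $L_i$ is an increment of $L$ caused by modifying the $i$th piece, and it depends on three consecutive pieces only. Within one residue class of $i$ modulo $3$, we can perform simultaneously the modifications that increase $L$ by $\|L_i\|_\infty$. Since $L$ is bounded, $\sum_i\|L_i\|_\infty\le C$ once $\delta$ is small in terms of $N$.

Put $b_i=e^{L_i}-1$, and let $E$ be an event depending on the spins in a compact set $K$. By Lemma~\ref{mix}(b), applied to one piece at a time, conditioning on $k$ pieces changes $\bar\mu(E)$ by at most $CkN^{-\lambda}$. Expanding $\prod_i(1+b_i)$ gives
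\begin{align*}
|\mu(E)-\bar\mu(E)|=|\operatorname{Cov}_{\bar\mu}(1_E,e^L)|
&\le CN^{-\lambda}\sum_{I\subset\{1,\dots,N\}}|I|\prod_{i\in I}\|b_i\|_\infty+CN(N\delta)^\lambda\\
&\le CN^{-\lambda}+CN(N\delta)^\lambda .
\end{align*}
Let $a\to0$, then $\delta\to0$, then $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{tv}}

It suffices to argue along subsequences. By Lemma~\ref{norm}, we may take $n_a=a^{1/8}$ for both sequences. Let $(f,U)$ and $(f',U')$ be the resulting representatives of $p$ and $p'$. We claim that
\begin{equation}\label{same}
\xi_a\text{ and }\xi'_a\text{ merge}\quad\Longrightarrow\quad f=f'\ \text{ and }\ G^\xi-G^{\xi'}=o(a).
\end{equation}
Indeed, by the Markov property, $X_o$ and $G$ are averages of the same observables in a subdomain. The latter are bounded uniformly in the boundary condition, by Lemmas~\ref{norm} and~\ref{apriori}.

\emph{Suppose that $p=p'$.} By Propositions~\ref{ferm} and~\ref{pm}, $\xi'_a$ merges with $\xi_a$ or with $-\xi_a$. In the second case \eqref{same} gives $f'=-f$. But $f'$ is a positive multiple of $f$, so $f=0$ and $p=(0,1)$. The same two propositions then show that both sequences merge with the free boundary condition, hence with each other.

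\emph{Suppose that the sequences merge.} Then $f=f'$, so $U'=U+k$ for a constant $k$. Assume $k\ne0$, say $k>0$. We show that $f=0$, in which case $p=p'=(0,1)$.

Let $X=a^{-1/2}G^\xi(\cdot,c_1)$ and $X'=a^{-1/2}G^{\xi'}(\cdot,c_1)$. By \eqref{same}, they have the same limit $F$ and the same $M$. So the limits $h_t$ of $H[X-tX_o]$ and $h'_t$ of $H[X'-tX'_o]$ satisfy
\[
h'_t=h_t+k_0-kt^2
\]
for some constant $k_0$.

Let $\ell_t$ and $\ell'_t$ be the upper limits of $h_t$ and $h'_t$ at $\partial\Omega$, on the double cover. Subharmonicity and the Beurling estimate give $\ell_t,\ell'_t\le0$. Suppose that the ghost amplitude of $X-tX_o$ vanishes or changes sign somewhere, for arbitrarily small $a$. By Lemma~\ref{sub}(c) and the maximum principle, $H[X-tX_o]$ then has a nonnegative maximum on every loop near $\partial\Omega$. So $\ell_t=0$ in that case, and similarly with primes.

For $t=0$ a sign change always occurs, whence $k_0=0$. Thus $\ell'_t<0$ for all $t\ne0$. The ratio $\alpha_y(X')/\alpha_y(X'_o)$ takes opposite values on the two sheets, so we must have
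\[
t_a:=\max_y|\alpha_y(X')/\alpha_y(X'_o)|\to0 .
\]
Apply Lemma~\ref{freetype} to $\max_{|t|\le t_a}H[X'-tX'_o]$. It shows that $h'_0$ is of free type. This is \eqref{bc} for the parameter $(0,1)$, and it holds for every source. The proof of Proposition~\ref{ferm} now gives $G^{\xi'}-G^{0}=o(a)$. By Proposition~\ref{pm}, $\xi'_a$ merges with the free boundary condition, and \eqref{same} yields $f'=0$. \qed

\section{Approximation by simple boundary conditions}\label{s:dense}

We describe simple boundary conditions on the unit circle and transport them to $\partial\Omega$ by $\varphi$.

\begin{proposition}\label{dense}
For each $p\in\M$ there are simple boundary conditions $\pi^N$, not depending on $\Omega$, with the following property. If $p^N$ is any subsequential limit of $\pi^N_a$ as $a\to0$, then $p^N\to p$ as $N\to\infty$.
\end{proposition}

We need one more lemma, proved in the Appendix.

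\begin{lemma}\label{arcs}
Let $(f,U)$ be a subsequential limit of a simple boundary condition. Then $f$ and $U$ extend continuously to the inside of each arc. On a free arc, $U$ is constant and $f$ is purely imaginary. On an arc of sign $\pm$, $U=0$ and $\pm f\ge0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{dense}]
The pairs $(f(s\zeta),U(s\zeta))$ tend to $p$ as $s\uparrow1$. So we may assume that $f$ is holomorphic near $\overline\D$ and that $U>0$ on the circle. There write $f=u+iv$ and $U=\alpha^2$ with $\alpha>0$, and put $b=u/\alpha$. By \eqref{param}, $f(0)$ is real and $\partial_\theta U=2uv$. Hence
\begin{equation}\label{lin}
u=b\alpha,\qquad\partial_\theta\alpha=bv,\qquad v\text{ is the conjugate function of }u .
\end{equation}

Let $\delta=2\pi/N$, $\theta_j=j\delta$ and $b_j=b(\theta_j)$. Let $\pi^N$ have the sign of $b_j$ on
\[
I_j=[\theta_j-l_j,\theta_j+l_j],\qquad l_j=b_j^2\delta^2/(2\pi),
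\]
and be free elsewhere. Let $p^N=(f_N,U_N)$, with $U_N(1/2)=1$. Let $\alpha_j^2$, with $\alpha_j\ge0$, be the value of $U_N$ between $I_j$ and $I_{j+1}$.

\emph{Step 1: the local structure.} By Lemma~\ref{arcs} and the Herglotz representation, $U_N+f_N(0)^2\log|\zeta|$ is the Poisson integral of a step function, plus possibly some atoms at the endpoints of the $I_j$. So $f_N^2$ is rational, with poles of order at most two at these endpoints. It changes sign at each endpoint, which excludes double poles, and hence atoms. The normalization gives $f_N(0)^2+\delta\sum_j\alpha_j^2\le C$.

Fix $j$ with $b_j\ne0$, and write $\zeta=e^{i(\theta_j+x)}$ and $l=l_j$. The function $q(x)=f_N\sqrt{l^2-x^2}$ is real on the real axis. It therefore extends holomorphically to $|x|\le\delta/2$. On the circle $|x|=\delta/2$ we have $|f_N|^2\le C+C\delta^{-1}\sum_k\alpha_k^2\le C\delta^{-2}$. So $|q|\le C$, and $|q^{(n)}|\le C_n\delta^{-n}$ on $|x|\le\delta/4$.

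Since $U_N=\im\int f_N^2dx$, the jumps of $U_N$ at $\pm l$ have size $\pi q(\pm l)^2/(2l)$. Using the sign in Lemma~\ref{arcs}, we find
\[
q(l)=b_j\delta\alpha_j/\pi,\qquad q(-l)=b_j\delta\alpha_{j-1}/\pi .
\]
Taylor expansion of $q$ gives
\begin{align}
m_j:=\int_{I_j}\re f_N\,d\theta&=\tfrac12b_j\delta(\alpha_j+\alpha_{j-1})+O(\delta^2),\label{mj}\\
\alpha_j-\alpha_{j-1}&=b_j\delta\,q'(0)+O(\delta^2).\notag
\end{align}

To compute $q'(0)$, consider the constant Laurent coefficient of $f_N$ in $l<|x|<\delta/2$. From the definition of $q$, it equals $iq'(0)+O(\delta)$. It can also be read from the Schwarz formula
\[
f_N=\frac i{2\pi}\sum_k\int_{I_k}\re f_N(e^{it})\cot\frac{\theta_j+x-t}2\,dt .
\]
The term $k=j$ contributes $O(l|m_j|)$. In the other terms, replacing $t$ by $\theta_k$ costs $O(|m_k|/|j-k|^2)$, where $|j-k|$ is the cyclic distance. Since $|m_k|\le C\sqrt\delta$, we obtain
\begin{equation}\label{aj}
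\frac{\alpha_j-\alpha_{j-1}}\delta=\frac{b_j}{2\pi}\sum_{k\ne j}m_k\cot\frac{\theta_j-\theta_k}2+O(\sqrt\delta).
\end{equation}
When $b_j=0$, both \eqref{mj} and \eqref{aj} hold trivially.

\emph{Step 2: the limit.} Convolution with $N^{-1}\cot(\theta_k/2)1_{k\ne0}$ has Fourier multiplier $-i(1-2n/N)$ for $0<n<N$, and $0$ for $n=0$. So it is a contraction in $L^2$, and it converges to the conjugation operator. By \eqref{mj} and \eqref{aj}, the linear interpolations of $(\alpha_j)$ are bounded in $L^2$, together with their derivatives.

Along a subsequence they converge uniformly to some $\tilde\alpha\ge0$, and $p^N\to(\tilde f,\tilde U)$. On the circle $\tilde U=\tilde\alpha^2$, and the pair $(\tilde f,\tilde\alpha)$ solves \eqref{lin} with the same $b$. Iterating \eqref{lin} shows that it is smooth.

\emph{Step 3: uniqueness.} Choose $t\ge0$ so that $\hat\alpha=\tilde\alpha-t\alpha$ vanishes at $\theta=0$, and let $\hat f=\tilde f-tf$. This pair again solves the linear system \eqref{lin}. So $\hat U=-\re\int\hat f^2d\zeta/\zeta$ can be normalized to equal $\hat\alpha^2$ on the circle.

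The function $\hat U$ is superharmonic and nonnegative, and it vanishes at $\zeta=1$. At that point $\hat f$ is purely imaginary, so the inward derivative of $\hat U$ is $\re\hat f(1)^2\le0$. Hopf's lemma forces $\hat U\equiv0$. Hence $(\tilde f,\tilde U)=(tf,t^2U)$, that is, $p^N\to p$.
\end{proof}

\section{Scaling limit of the magnetization field}\label{s:field}

Let $\xi_a\to p$. Let $\pi^N$ be any simple boundary conditions whose subsequential limits tend to $p$, as in Proposition~\ref{dense}. For every compact $K$,
\begin{equation}\label{approx}
\lim_{N\to\infty}\limsup_{a\to0}\|\mu^{\xi_a}-\mu^{\pi^N_a}\|_K=0 .
\end{equation}
Otherwise a diagonal sequence $\pi^N_{a_N}\to p$ would contradict Theorem~\ref{tv}.

Surround distinct points $z_1,\dots,z_k$ by disjoint discs. Given the spins outside the discs, the $\sigma_{z_i}$ are independent. By monotonicity and (F4), their conditional means are $O(a^{1/8})$. So, for a compact $K$ containing neighbourhoods of the discs,
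\[
a^{-k/8}\bigl|\E^\xi[\sigma_{z_1}\cdots\sigma_{z_k}]-\E^{\xi'}[\sigma_{z_1}\cdots\sigma_{z_k}]\bigr|\le C\|\mu^\xi-\mu^{\xi'}\|_K .
\]
By \eqref{approx} and (F5), the rescaled correlations under $\xi_a$ converge locally uniformly. Their limit is the limit, as $N\to\infty$, of the correlation functions of \cite{CHI2} for $\pi^N$. It is continuous and depends only on $p$. It is covariant, because the same $\pi^N$ serve for $\Omega$ and for $\D$.

We pass to the field as in \cite[Section 3]{CGN}. Ginibre's inequality gives $|\E^\xi\prod\sigma_{z_i}|\le\E^+\prod\sigma_{z_i}$. So tightness in $\mathcal H^{-3}$ and the uniform exponential moments of \cite[Proposition 3.5]{CGN} carry over from plus to all boundary conditions.

Moreover $\E^+\prod\sigma_{z_i}\le\prod C(a/d_i)^{1/8}$, where $d_i$ is $a$ plus the distance from $z_i$ to $\partial\Omega$ and the other points. This makes the rescaled correlations uniformly integrable. So the moments of $\Phi^a$, tested against a smooth function, converge to the integrals of the limiting correlations, and they determine the limit law.

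Thus $\Phi^a$ converges to a field $\Phi_{\Omega,p}$ that depends only on $\Omega$ and $p$. A change of variables in the moments gives its covariance. This proves Theorem~\ref{cov} and the ``if'' part of Theorem~\ref{main}(i).

Taking $\xi_a=\pi^{N(a)}_a$, with $N(a)\to\infty$ slowly, proves Theorem~\ref{main}(ii). A diagonal argument then shows that the law of $\Phi_{\Omega,p}$ is continuous in $p$. By Proposition~\ref{compact}, there are no other scaling limits.

\begin{proof}[Proof of Corollary~\ref{list}]
Enumerate the $\pi^N$ attached to a countable dense subset of $\M$. If the statement failed, there would be $a_n\to0$ and $\xi_n$ at distance at least $\epsilon$ from the first $n$ of them. A subsequence of $\xi_n$ converges in $\M$, and this contradicts \eqref{approx}.
\end{proof}

\section{Distinct parameters give distinct fields}\label{s:inj}

The next proposition completes the proof of Theorem~\ref{main}. It gives the ``only if'' part of (i) by Proposition~\ref{compact}, and it gives (iii) because $\M$ is compact.

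\begin{proposition}\label{inj}
If $\Phi_{\Omega,p}$ and $\Phi_{\Omega,p'}$ have the same law, then $p=p'$.
\end{proposition}

We first make the fusion rule uniform in the boundary condition.

\begin{lemma}\label{ope}
Consider the model in a fixed disc centred at $z$, and let $|w-z|=r$. There is $c_0\ne0$ such that, as $a\to0$ and then $r\to0$, uniformly in $\xi$,
\[
\frac{\E^\xi[\sigma_z\sigma_w]}{\E^+[\sigma_z\sigma_w]}=1+c_0\,r\,a^{-1}\bigl(\E^\xi[\varepsilon_z]-\E^+[\varepsilon_z]\bigr)+o(r).
\]
\end{lemma}

\begin{proof}
Use \eqref{det} with $\xi'\equiv1$. Here $\|\mathsf E\|_{\rm HS}\le C$ by Lemma~\ref{apriori}. Let $\mathsf W$ be the derivative of $\G'_{1+t\varepsilon_z}$ at $t=0$. Differentiating \eqref{det} gives
\[
2\bigl(\E^\xi[\varepsilon_z]-\E^+[\varepsilon_z]\bigr)=-\operatorname{tr}(\mathsf E\mathsf W).
\]
The observable $\sigma_z\sigma_w$ is a product of $\sigma_e$ along a path, hence Gaussian. By (F5), $\mathsf W=O(a^2)$ and
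\[
\G'_{\sigma_z\sigma_w}-\G'=c_0ra^{-1}\mathsf W+o(ra)\quad\text{on }\Gamma\times\Gamma .
\]
These estimates extend to the diagonal of $\Gamma\times\Gamma$ by the maximum principle, since the singular parts cancel. So the square of the ratio in the lemma is $1-c_0ra^{-1}\operatorname{tr}(\mathsf E\mathsf W)+o(r)$.

Finally, the ratio cannot be close to $-1$. Indeed, FKG gives $\E^\xi[\sigma_z\sigma_w]\ge-Ca^{1/4}$, while $\E^+[\sigma_z\sigma_w]\asymp(a/r)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inj}]
Take $\xi_a\to p$ and $\xi'_a\to p'$. Their limiting spin correlations agree. Let $O$ be either $1$ or $a^{-1/8}\sigma_u$, where $u$ is a vertex of the face $o$. Apply Lemma~\ref{ope} in disjoint discs and use the Markov property. This shows that the limits
\[
\langle O\varepsilon_z\rangle=\lim a^{-1}\E[O\varepsilon_z],\qquad\langle O\varepsilon_z\varepsilon_w\rangle=\lim a^{-2}\E[O\varepsilon_z\varepsilon_w]
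\]
exist and depend linearly on the spin correlations with the same parity as $O$.

By the Markov property and Lemma~\ref{apriori}, $G_O-\E[O]G_\infty$ is locally bounded by $Ca$ away from $u$. By (F1) and (F2), a subsequential limit of $a^{-1}G_O(c,c')$, with $c\to z$ and $c'\to w$, has the form
\[
\re\bigl(\bar\eta_c\bar\eta_{c'}Y(z,w)+\bar\eta_c\eta_{c'}Y^*(z,w)\bigr).
\]
Here $Y$ is holomorphic off the diagonal, with a pole fixed by $\langle O\rangle$. The function $Y^*$ is holomorphic in $z$ and antiholomorphic in $w$.

The energy is a product of two adjacent fermions, so $Y^*(z,z)$ is a fixed nonzero multiple of $\langle O\varepsilon_z\rangle$. This determines $Y^*$ by analytic continuation. Next, by Wick's rule,
\[
\langle O\rangle\langle O\varepsilon_z\varepsilon_w\rangle-\langle O\varepsilon_z\rangle\langle O\varepsilon_w\rangle
\]
is a fixed nonzero multiple of the determinant $|Y|^2-|Y^*|^2$ of the above bilinear form. So $|Y|$ is determined too.

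For $O=1$, the pole fixes the phase of $Y$. Hence $G^\xi-G^{\xi'}=o(a)$. Proposition~\ref{pm} and Theorem~\ref{tv} give $p'=p$ or $p'=-p$.

Suppose that $p'=-p$. Then $\Phi_{\Omega,p}$ has a symmetric law, so all its odd correlations vanish. For $O=a^{-1/8}\sigma_u$ we get $Y=Y^*=0$. That is, $G_{\sigma_u}=o(a^{9/8})$ away from $u$.

Fix a corner $c$ away from the origin. Near $u$, the function $X=G_{\sigma_u}(c,\cdot)$ is an s-holomorphic spinor branching around the vertex $u$, and $X(u,o)=\pm X_o(c)$. By (F1), $H[X]$ is superharmonic on faces. Its Laplacians at the four faces around $u$ can all vanish only if the complex form of $X$ is constant around the branch point, hence zero. Their sum is therefore at most $-c\,X(u,o)^2$.

The sum of all the Laplacians in a small fixed disc $B$ around $u$ is the flux of $H[X]$ through $\partial B$. Thus
\[
X_o(c)^2\le Ca^{-1}\max_{\partial B}X^2=o(a^{5/4}).
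\]
Since $n_a\asymp a^{1/8}$ by Lemma~\ref{norm}, this means that $f=0$. So $p=-p=p'$.
\end{proof}

\appendix
\section{A priori estimates}

\subsection{Mixing in an arbitrary field}

\begin{lemma}\label{mix}
Consider the critical Ising model on a subgraph of $\Omega_a$, with any external field. For disjoint vertex sets $A_1,A_2$, let $Z(\eta_1,\eta_2)$ be the partition function with given spins on them, and let
\[
\Theta=\max\Bigl|\log\frac{Z(\eta_1,\eta_2)Z(\eta'_1,\eta'_2)}{Z(\eta_1,\eta'_2)Z(\eta'_1,\eta_2)}\Bigr| .
\]
\begin{enumerate}
\item[(a)] If $\operatorname{dist}(A_1,A_2)\ge d$, then $\Theta\le C(d)$.
\item[(b)] Suppose that every path from $A_1$ to $A_2$ crosses one of two annuli with radii $r<R$ that avoid $A_1\cup A_2$. If $r/R$ is small, then $\Theta\le C(r/R)^\lambda$, with $\lambda>0$ universal.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log Z$ is supermodular, by the FKG lattice condition. So $\Theta\le2\Theta_0$, where $\Theta_0$ is the value obtained with all-plus and all-minus configurations.

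Contract each $A_i$ to one spin $s_i$, and add fields at $s_1,s_2$ that cancel the effective fields there. Then $\operatorname{Cov}(s_1,s_2)=\tanh(\Theta_0/4)$. Ding, Song and Sun \cite{DSS} proved that, in a ferromagnetic Ising model with any external field, the covariance of two spins is at most its zero-field value. That value is the FK probability of connecting the two wired sets.

By the RSW theorem of \cite{DHN}, an annulus of fixed modulus contains a dual circuit with probability bounded below, whatever the boundary condition. So the connection probability is at most $1-c(d)$ in case (a), and at most $C(r/R)^\lambda$ in case (b).
\end{proof}

\subsection{Proof of Lemma~\ref{apriori}}

Let $B_s$ be the disc of radius $sr$ around $c_0$, with $B_3\subset\Omega$. Put
\[
X=a^{-1/2}G^\xi(\cdot,c_0),\qquad W=X-a^{-1/2}G_\infty(\cdot,c_0),\qquad M=1+a^{-1/2}\max_{B_2}|W| .
\]
On $B_2\setminus B_{1/2}$, the oscillation of $H[X]-H[W]$ is at most $CM$. Since $H[W]$ is subharmonic in $B_2$,
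\[
m:=\max_{\partial B_1}H[X]\le\max_{\partial B_2}H[X]+CM .
\]

The ghost amplitude of $X$ changes sign somewhere. By Lemma~\ref{sub}(c) and the maximum principle, both maxima above are nonnegative. The maximum principle outside $B_1$ also gives $\max_{\partial B_2}H[X]\le(1-c)m$. Hence $m\le CM$, and $H[X]\le CM$ outside $B_1$.

Lemma~\ref{reg} now gives $|H[X]|\le CM$ and $X^2\le CMa$ on compact subsets of $\Omega\setminus\overline{B_1}$. The maximum principle for $W$ in $B_2$ then yields $M^2\le CM$. So $M\le C$, and the lemma follows. \qed

\subsection{Estimates near a boundary arc}

Let $d(v)=a+\operatorname{dist}(v,\partial\Omega)$. Part (a) below is a Levinson--Sj\"oberg type iteration. Part (b) is the argument of \cite[Remark 6.3]{CS2}.

\begin{lemma}\label{local}
Let $T_a$ be subharmonic in a fixed neighbourhood in $\Omega$ of a point $x\in\partial\Omega$, with $T_a(\g)=0$.
\begin{enumerate}
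\item[(a)] Suppose that $|T_a(v)-T_a(v_0)|\le Cd(v)^{-n}$ for some $n$ and some fixed interior point $v_0$. Then $T_a$ is bounded above near $x$.
\item[(b)] Suppose that $T_a$ is bounded above, is nonnegative at the neighbours of $\g$, and converges to $T$ locally uniformly in the interior. Then $T$ is not negative throughout any neighbourhood of $x$ in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $k=T_a(v_0)^+$, and let $m(s)$ be the maximum of $T_a^+$ within distance $s$ of $x$. Fix a small $\epsilon$. Use the Beurling estimate at vertices with $d(v)\le\epsilon t$, and the hypothesis at the others. This gives
\[
m(s)\le2^{-n-1}m(s+t)+k+Ct^{-n}.
\]
Iterating with $t=2^{-j}s_0$ yields $m(s_0)\le C(k+1)$ for a small fixed $s_0$. By the Beurling estimate again, $T_a\le(k+1)/2$ at a fixed interior point close to $x$. If $k>0$, the hypothesis gives $T_a\ge k-C$ at that point. So $k\le C$.

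(b) Let $V$ be the part of $\Omega$ within a small distance of $x$, and let $\Gamma=\partial V\cap\Omega$. Let $w$ be discrete harmonic in $V$, equal to $1$ on a short boundary arc $I$ around $x$ and to $0$ on the rest of $\partial V$. Green's formula gives
\[
0\le\sum_{e=v\g\in I}\kappa_eT_a(v)\le\sum_{v\in\Gamma}T_a(v)\phi(v),
\]
where $\phi\ge0$ is the flux of $w$ into $\Gamma$. The total mass of $\phi$ is at most the effective conductance between $I$ and $\Gamma$, which is bounded. Its mass on the middle part of $\Gamma$ is bounded below. Near the ends of $\Gamma$, $T_a^+$ is uniformly small by the Beurling estimate. So if $T<0$ on $\Gamma$, the right side is negative for small $a$, a contradiction.
\end{proof}

Let $\xi,\xi'$ agree near $x$. Let $X,X'$ be their spinors $X_o$, divided by the constants $n_a,n'_a$ from the proof of Proposition~\ref{compact}. Apply Lemma~\ref{reg} along chains of Whitney balls, and Lemma~\ref{sub}(b) at the lattice scale. This gives $X^2+X'^2\le Ca\,d^{-n}$ for some $n$. Lemma~\ref{local}(a) then shows that
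\begin{equation}\label{upper}
H[sX-tX']\le C\quad\text{near }x,\text{ for }|s|,|t|\le1 .
\end{equation}
Using both signs of $t$, we see that $H[X,X']$ is bounded on interior compact sets near $x$.

\begin{proof}[Proof of Lemma~\ref{norm}]
By Lemma~\ref{reg}, it suffices to show that $n_a\asymp a^{1/8}$. This holds for $\xi\equiv1$ by (F4). Any $\xi$ can be turned into $\xi\equiv1$ in two steps, each leaving half of the boundary unchanged. So it is enough to exclude $n'_a/n_a\to0$ when $\xi,\xi'$ agree on a fixed arc.

Let $x$ be the midpoint of this arc. For $y$ near $x$, join $o$ to $y$ by a path $\gamma$ that stays away from the rest of the boundary. Lemma~\ref{mix}(a) gives $\E^\xi[D_\gamma]\le C\E^{\xi'}[D_\gamma]$, that is,
\[
0<\alpha_y(X)/\alpha_y(X')\le t_a:=Cn'_a/n_a .
\]
So, near $x$, the function $T_a=\max_{0\le t\le t_a}H[X-tX']$ is nonnegative at the neighbours of $\g$. If $t_a\to0$, then $T_a$ is bounded above by \eqref{upper}, and along a subsequence it converges to $-U<0$. This contradicts Lemma~\ref{local}(b).
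\end{proof}

\begin{proof}[Proof of Lemma~\ref{arcs}]
On a free arc, the ghost amplitude of $X$ is a constant $\alpha$. The function $H[X]+\alpha^2$ vanishes on the boundary faces of the arc and is superharmonic on interior faces. It is also the primitive of the local solution obtained by replacing $\alpha$ with $0$. So it is subharmonic on vertices, with value $0$ at $\g$.

Apply Lemma~\ref{local}(a) to this function on vertices, and to its negative on faces. With the Beurling estimate, this shows that it is bounded and that its limit vanishes on the arc. Hence $U$ is constant on the arc, and $f^2$ extends analytically across it with real values. By Lemma~\ref{local}(b), the inward derivative of $-U$ is nonnegative. That is, $f^2\le0$.

A plus arc is a free arc for the dual model. There $H$ is superharmonic on faces, with boundary value $0$ and modified boundary conductances \cite[Section 3.6]{CS2}. The same argument gives $U=0$ on the arc. Since $U>0$ inside, $f$ is real on the arc.

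To find the sign, let $X'$ be the normalized spinor for $\xi'\equiv1$, rescaled so that its limit is $1$. For $s\in[0,1]$, the limit of $H[sX-(1-s)X']$ likewise vanishes on the arc. Its inward derivative is $-(sf-(1-s))^2$. If $f(x)<0$, the maximum of these limits over $s$ is negative near $x$. But both ghost amplitudes are positive, so $\max_sH[sX-(1-s)X']\ge0$ at the neighbours of $\g$. This contradicts Lemma~\ref{local}(b). Minus arcs follow by symmetry.
\end{proof}

\end{document}
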